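\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{The Furstenberg set conjecture in $\RR^3$ for sets with regular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a set in $\RR^3$ contains, in every direction, a subset of a line whose Hausdorff and packing dimensions both equal $s$. We prove that the set has Hausdorff dimension at least $1+2s$, which is the bound predicted by the three-dimensional Furstenberg set conjecture. The underlying discretized estimate is sharp for every $0<s\le 1$. The case $s=1$ is the Kakeya set theorem of Wang and Zahl, of which we obtain a new proof. The only deep input is the planar Furstenberg estimate.
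\end{abstract}

\section{Introduction}
The following fractal relatives of Besicovitch sets were popularized by Wolff \cite{w99}.

\begin{definition}
Let $0<s\le1$. A set $E\subset\RR^n$ is an \emph{$s$-Furstenberg set} if for each $e\in S^{n-1}$ there is a Borel set $E_e\subset E$, contained in a line with direction $e$, such that $\dim_H E_e\ge s$. It has \emph{regular fibres} if one can arrange that $\dim_H E_e=\dim_P E_e=s$ for all $e$.
\end{definition}

Here $\dim_H$ and $\dim_P$ are Hausdorff and packing dimension. Wolff conjectured that the least dimension of a planar $s$-Furstenberg set is $(1+3s)/2$. Katz and Tao \cite{kt} and Bourgain \cite{bour} brought sum-product theory to bear on this question, and Di Benedetto and Zahl \cite{dz} made the resulting gain explicit near $s=1/2$. Orponen and Shmerkin \cite{os} then proved the sharp bound for regular families of lines, and Ren and Wang \cite{rw} proved it in general.

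In three dimensions, the product of two copies of Wolff's lattice example suggests the following.

\begin{conjecture}\label{conj}
Every $s$-Furstenberg set in $\RR^3$ has Hausdorff dimension at least $1+2s$.
\end{conjecture}

A more general discretized conjecture was posed by Wang and Wu \cite[\S0.5]{ww}. Discrete analogues were proved by Guth and Katz \cite{gk} and Zhang \cite{zhang}, and an analogue for well-spaced tubes by Guth, Solomon, and Wang \cite{gsw}. When $s=1$, Conjecture \ref{conj} is the Kakeya set theorem of Wang and Zahl \cite{wz1,wz2}; see also \cite{gwz}. For $s<1$, the strongest bounds that we know of in the literature are
\[
1+s,\qquad \tfrac34+\tfrac74s,\qquad 3s.
\]
These follow, respectively, from projecting to a plane, from the two-ends hairbrush estimate in \cite{ww}, and from the Kakeya maximal estimate in the preprint \cite{oai}. Each is smaller than $1+2s$ for all $0<s<1$. We obtain the conjectured bound, for every $s$, when the fibres are regular.

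\begin{theorem}\label{main}
Let $0<s\le 1$. Every $s$-Furstenberg set in $\RR^3$ with regular fibres has Hausdorff dimension at least $1+2s$.
\end{theorem}

No regularity or stickiness is assumed of the family of lines, and the fibres on different lines may be unrelated. We do not prove Conjecture \ref{conj} for arbitrary fibres. A subset of a line with Hausdorff dimension one also has packing dimension one, so Theorem \ref{main} contains the Kakeya set theorem in $\RR^3$. Our proof uses neither that theorem nor its sticky case.

\section{Discretized Furstenberg sets in $\RR^3$}
Write $\cE_r(X)$ for the $r$-covering number of $X$. Points of $\RR^3$ are written $(t,x)\in\RR\times\RR^2$, and we call $t$ the time. A line is the graph of a map $\ell(t)=at+b$, and we identify it with $(a,b)\in\RR^4$. For $\rho_1\ge\rho_2$, a \emph{$\rho_1\times\rho_2$ plank} is a set of lines of the form $(a_0,b_0)+R\times R$, where $R\subset\RR^2$ is a $\rho_1\times\rho_2$ rectangle centered at the origin, with any orientation.

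\begin{definition}
A nonempty $\delta$-separated set $T\subset[0,1]$ is \emph{$(\delta,s,C)$-regular} if, for all $\delta\le r\le1$ and all intervals $J$ of length $r$,
\[
\#(T\cap J)\le Cr^s\,\#T\quad\text{and}\quad \cE_r(T)\le Cr^{-s}.
\]
\end{definition}

\begin{proposition}\label{disc}
For all $0<s\le1$ and $\eps>0$ there is $\eta>0$ such that the following holds for all small $\delta$. Let $\Delta\ge1$, and let $L\subset[-1,1]^4$ be a nonempty $\delta$-separated set of lines with
\begin{equation}\label{plankCond}
\#(L\cap W)\le \Delta\,\rho_1^{2-s}\rho_2^{s}\,\#L
\end{equation}
for every $\rho_1\times\rho_2$ plank $W$, $\delta\le\rho_2\le\rho_1\le1$. For each $\ell\in L$ let $T_\ell$ be $(\delta,s,\delta^{-\eta})$-regular. Then
\begin{equation}\label{discBound}
\cE_\delta\big(\{(t,\ell(t)):\ell\in L,\ t\in T_\ell\}\big)\ge \Delta^{-1}\delta^{-1-2s+\eps}.
\end{equation}
\end{proposition}

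Appendix \ref{sharp} shows that the exponent $1+2s$ is best possible. The Frostman convex Wolff axiom has $\rho_1\rho_2$ in place of $\rho_1^{2-s}\rho_2^s$, and so implies \eqref{plankCond}. Thus Proposition \ref{disc} proves the case $t=1$ of the three-dimensional conjecture in \cite[\S0.5]{ww} for regular shadings, under a weaker hypothesis on the lines.

The hypothesis on $T_\ell$ cannot be relaxed to a two-ends condition, since Cohen \cite{cohen} has disproved the two-ends conjecture of \cite{ww} in $\RR^3$. In the other direction, Ahlfors regularity with a constant independent of $\delta$ forces a larger exponent in the plane \cite{cswz}. For this reason we claim sharpness for Proposition \ref{disc}, but not for Theorem \ref{main} within its class of sets.

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{disc}]
Fix $\eps>0$, and take the corresponding $\eta<s$. For each $a\in[-1,1]^2$, Frostman's lemma and the definition of packing dimension give a line $\ell_a$ with slope $a$, a set $T_a$ of times at which $\ell_a$ meets $E$, and a probability measure $\mu_a$ on $T_a$, such that
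\[
\mu_a(J)\le C_a|J|^{s-\eta/2},\qquad \cE_r(T_a)\le C_ar^{-s-\eta/2}\quad(0<r\le1).
\]
By countable subadditivity, after restricting the measures and translating $E$, the slopes with $C_a\le C$, $T_a\subset[0,1]$ and $\ell_a\in[-1,1]^4$ have positive outer measure for some $C$.

Let $d>\dim_HE$. Cover $E$ by dyadic cubes, using at most $2^{kd}$ of side $2^{-k}$ for each $k\ge k_0$, where $k_0$ is as large as we wish. For some $k\ge k_0$ there is a set of the above slopes, of outer measure $\gtrsim k^{-2}$, for which the cubes of side $\delta=2^{-k}$ capture $\mu_a$-mass at least $k^{-2}$. A maximal $\delta$-separated set of these slopes gives a set $L$ satisfying \eqref{plankCond} with $\Delta\lesssim k^2$. On each line, pigeonholing the captured masses of the dyadic $\delta$-intervals gives a $(\delta,s,\delta^{-\eta})$-regular set of captured times. Letting $k_0\to\infty$ in \eqref{discBound} yields $d\ge1+2s-\eps$.
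\end{proof}

To prove Proposition \ref{disc}, we restate it as an entropy inequality and study an extremal counterexample. Section \ref{selfSec} rules out self-similar counterexamples, and Section \ref{redSec} reduces to that case. This outline is the one used for the Kakeya problem in \cite{wz1,wz2,gwz}. The planes and grains in Section \ref{selfSec} go back to Katz, \L aba, and Tao \cite{klt}. Factoring through the densest planks, and comparing an extremizer with its restriction to a ball, are ideas from \cite{wz2,gwz}. We also draw on local entropy averages \cite{hs}, multi-parameter branching functions \cite{cpz}, Wolff's hairbrush \cite{w95}, and the bootstrapping of radial projections in \cite{sw,osw}. According to the account in \cite{xie}, entropy and a pinned estimate for products and slopes are also used in OpenAI's work on the Kakeya problem.

Two difficulties are particular to $s<1$. First, sparse shadings need not fill out the planks that contain them. The unequal exponents in \eqref{plankCond} address this. They sit at the two endpoints of the nontrivial range of the planar theorem, and they make an eccentric plank strictly inefficient for a counterexample (Lemma \ref{plankLem}). Second, we need planes and grains at the exact threshold $1+2s$. We find them by applying the planar theorem twice, in a frame spanned by two lines through a common point.

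\section{Tools from information theory}
From now on $0<s\le1$ is fixed, $\delta$ runs through a sequence tending to $0$, and we pass to subsequences freely. For each $\delta$ we have a finite probability space. A \emph{variable} is a sequence of random variables, each taking $\delta^{-O(1)}$ values. A variable $X$ in $\RR^n$ is \emph{bounded} if $|X|\le\delta^{-o(1)}$. For $u\ge0$, we write $X_u$ for the lower corner of the dyadic cube of side $2^{-\lfloor u\log_2(1/\delta)\rfloor}$ containing $X$.

We call $X$ \emph{uniform}, with \emph{entropy} $H(X)$, if all of its values have probability $\delta^{H(X)+o(1)}$, with a common error term. A \emph{refinement} is obtained by conditioning on an event of probability $\delta^{o(1)}$.

\begin{lemma}
Every countable family of variables is uniform on some refinement. If $X$ is uniform both before and after a refinement, then its entropy does not change.
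\end{lemma}
\begin{proof}
Consider the first $N$ variables. Discard their values of negligible probability and pigeonhole. This gives an event of probability $\pi\gtrsim_N|\log\delta|^{-N}$ on which, for each variable, the original probabilities of its values agree up to a factor of two. Repeatedly delete from this event any level set, of any of the $N$ variables, in which the surviving part has relative measure less than $\pi/2N$. At most $\pi/2$ is lost. Now let $N\to\infty$ slowly. For the second claim, after a refinement $X$ has at most $\delta^{-H(X)-o(1)}$ values, each of probability at most $\delta^{H(X)-o(1)}$.
\end{proof}

Whenever we introduce new variables, we silently refine so that all finite tuples of the variables in use are uniform. It suffices to do this for rational scale parameters. Then $H$ is the limit of Shannon entropy divided by $\log(1/\delta)$. Hence conditional entropy and mutual information $I$ obey the usual rules, and are Lipschitz in the scale parameters.

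We say that $X$ and $Y$ are \emph{independent given $Z$} if $I(X;Y\mid Z)=0$. We say that $Y$ \emph{determines} $X$ if $H(X\mid Y)=0$, or equivalently if each value of $Y$ is compatible with $\delta^{-o(1)}$ values of $X$. In that case we can refine so that $X$ is a function of $Y$. Variables that determine each other are \emph{equivalent}. Factors $\delta^{o(1)}$ in distances do not affect entropies, and we allow $O(\cdot)$ to hide them. We use three operations.
\begin{itemize}
\item \emph{Conditioning.} Conditioning on any value of $Y$ gives spaces with entropy function $H(\cdot\mid Y)$.
\item \emph{Copying.} A \emph{copy $X'$ of $X$ over $Y$} is obtained by sampling the whole space again, conditionally independently given $Y$. If $X_e$ is a function of $Y$ and $H(X_u\mid Y)>0$ for all $u>e$, then $|X-X'|=\delta^{e+o(1)}$ with probability tending to one, and we refine to that event.
\item \emph{Limits.} Replacing $\delta$ by $\delta^h$ divides scale parameters and entropies by $h$. Suppose that we have infinitely many sequences of spaces whose entropy functions converge. Choosing a sufficiently late term from each gives a sequence with the limiting entropy function. The same applies to the function $\Lambda$ defined below.
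\end{itemize}

We quote the planar Furstenberg estimate \cite[Theorem 4.1]{rw}, after point-line duality.

\begin{theorem}[Ren--Wang]\label{RW}
Let $0<\sigma\le1$, $0<d\le2$, and $\eps>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $L\subset[-1,1]^2$ be a nonempty $\delta$-separated set of planar lines with $\#(L\cap B_r)\le\delta^{-\eta}r^d\#L$ for all balls of radius $r\ge\delta$. For $\lambda\in L$, let $T_\lambda\subset[0,1]$ be $\delta$-separated, with $\#T_\lambda\sim M$ and $\#(T_\lambda\cap B_r)\le\delta^{-\eta}r^\sigma M$ for $r\ge\delta$. Then the set of points $(\tau,\lambda(\tau))$, $\tau\in T_\lambda$, has $\delta$-covering number at least $\delta^{\eps-\psi_\sigma(d)}M$, where
\[
\psi_\sigma(d)=\min\{d,\ (d+\sigma)/2,\ 1\}.
\]
\end{theorem}

\begin{lemma}\label{planar}
Let $\lambda$ be a bounded random planar line, $\tau$ a bounded real variable, and $q=(\tau,\lambda(\tau))$. Let $0<\sigma\le1$, $0\le d\le2$, and $\eta\ge0$. Suppose that $H(\lambda_u)\ge du-\eta$ and $H(\tau_u\mid\lambda_h)\ge\sigma u$ for $0\le u\le h$. Then
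\[
I(\lambda_h;q_h)\ge h\psi_\sigma(d)-\eta.
\]
\end{lemma}
\begin{proof}
We may take $h=1$ and $d>0$. If $\eta=0$, then by uniformity Theorem \ref{RW} applies to the values of $\lambda_1$ and the compatible values of $\tau_1$. It gives $H(q_1)\ge\psi_\sigma(d)+H(q_1\mid\lambda_1)$, as required.

For $\eta>0$, choose $N=\lceil\delta^{-\eta}\rceil$ points $z^i\in[0,1]^2$ uniformly and independently. For a dyadic square $S$ of side $\rho\ge\delta$, the numbers $\mathbb P(\lambda+z^i\in S)$ are at most $\delta^{-o(1)}N\rho^d$ and have mean at most $\rho^2$. By Chernoff's inequality we can fix the $z^i$ so that their average is at most $\delta^{-o(1)}\rho^d$ for every $S$. Let $z$ be an independent uniform choice among the $z^i$. The first case applies to $\lambda+z$, and gives
\[
\psi_\sigma(d)\le I(\lambda_1,z;q_1,z)=I(\lambda_1;q_1)+\eta.\qedhere
\]
\end{proof}

\begin{lemma}\label{density}
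Suppose that $0\le P(u,v)\le v-u$ and $P(u,w)\ge P(u,v)+P(v,w)$ for all $u\le v\le w$ in an interval. Then there is a function $P'$ with $\int_u^vP'\le P(u,v)$ such that almost every $\gamma$ is \emph{typical}, meaning that
\[
P(\gamma+u,\gamma+v)=(v-u)P'(\gamma)+o(h)\quad\text{uniformly for }0\le u\le v\le h,\text{ as }h\to0.
\]
\end{lemma}
\begin{proof}
Let $P_*(u,v)$ be the infimum of the sums of $P$ over finite partitions of $[u,v]$. This is additive and Lipschitz, so it is the integral of a function $P'$. The difference $R=P-P_*$ is nonnegative and superadditive, and has sum less than any given $\eps$ over some partition. By Vitali's covering theorem, the set where $\limsup_{h\to0} R(\gamma,\gamma+h)/h>\eta$ has outer measure at most $\eps/\eta$. It is therefore null. Now apply Lebesgue's differentiation theorem to $P_*$.
\end{proof}

\subsection{Arrangements and planks}

\begin{definition}
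An \emph{arrangement} is a pair of bounded variables $\ell=(a,b)\in\RR^4$ and $t\in\RR$, with $\ell=\ell_1$ and $t=t_1$, such that
\begin{equation}\label{time}
H(t_{w'}\mid t_w,\ell)\ge s(w'-w)\qquad(0\le w\le w'\le1).
\end{equation}
We write $x=\ell(t)$, $p_w=(t_w,x_w)$, and $p=p_1$.
\end{definition}

For $0\le u\le v\le1$, a plank has \emph{shape} $(u,v)$ if its dimensions are $\delta^{u+o(1)}\times\delta^{v+o(1)}$. Let $\delta^{\Lambda(u,v)+o(1)}$ be the largest probability that $\ell$ lies in a given $\delta^u\times\delta^v$ plank. The function $\Lambda$ is Lipschitz, and refinement cannot decrease it. Put
\[
G(u,v)=\Lambda(u,v)-(2-s)u-sv,\qquad \Phi[\beta,\gamma]=\min_{\beta\le u\le v\le\gamma}G(u,v),
\]
and write $g(u)=G(u,u)=H(\ell_u)-2u$. A \emph{random plank} of shape $(u,v)$ is a function $K$ of $\ell$, each of whose values is assigned a plank of that shape containing $\ell$. It satisfies $H(K)\ge\Lambda(u,v)$.

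An arrangement is \emph{factored} if, for each $(u,v)$, the values of $\ell$ can be covered by $\delta^{-\Lambda(u,v)-o(1)}$ planks of shape $(u,v)$. In that case there are random planks with $H(K)=\Lambda(u,v)$, and further refinements are factored with the same $\Lambda$.

\begin{lemma}\label{factor}
Every arrangement has a factored refinement. For arrangements indexed by the values of a variable $Y$, this can be achieved simultaneously, with a common function $\Lambda$.
\end{lemma}
\begin{proof}
Fix a shape. Repeatedly select a plank with the largest remaining mass and remove its lines. Pigeonhole the removed masses, and keep the parts whose mass lies in one range $[\pi,2\pi]$. Since the masses decrease, every plank contains at most $2\pi$ of the retained mass. The retained lines are covered by at most $1/\pi$ planks. Both facts survive refinement, up to factors $\delta^{o(1)}$. Do this for a slowly growing finite set of rational shapes, and extend by continuity. For the second claim, run the selection separately for each value of $Y$ and pigeonhole the conditional masses jointly.
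\end{proof}

Let $0\le\beta<\gamma\le1$ and $h=\gamma-\beta$. The \emph{window} $[\beta,\gamma]$ is the arrangement obtained by conditioning on $\ell_\beta$, replacing $\ell$ by $\delta^{-\beta}(\ell-\ell_\beta)$, replacing $\delta$ by $\delta^h$, and rounding the line and time to the new resolution. Its function $G$ is at least
\[
(u,v)\mapsto \big(G(\beta+hu,\beta+hv)-g(\beta)\big)/h.
\]
If the original arrangement is factored, then so is the window and equality holds, because a plank of shape $(u,v)$ with $u\ge\beta$ determines $\ell_\beta$.

\section{An incidence theorem for self-similar arrangements}\label{selfSec}
We call an arrangement \emph{self-similar}, with exponents $A,B$ and $c=A+B-2$, if it has the following properties.
\begin{itemize}
\item[(A)] $\ell$ and $t$ are independent.
\item[(B)] $H(a_\beta,x_\gamma\mid t)=A\beta+B\gamma$ for $0\le\beta\le\gamma\le1$.
\item[(C)] $G(u,v)\ge\min\{cu,cv\}$ for $0\le u\le v\le1$.
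\end{itemize}
By (A), conditioning on $t$ or on $t_w$ has the same effect on the entropies of variables determined by $(\ell,t_w)$. We use observations of this kind repeatedly. In particular, windows and limits of windows are self-similar with the same exponents.

\begin{proposition}\label{selfProp}
Every self-similar arrangement satisfies $B\ge1+s+\min\{0,c\}$.
\end{proposition}

\begin{proof}
Suppose not. Then
\begin{equation}\label{AB}
B<1+s,\qquad A>1-s,\qquad\text{and hence}\qquad B<A+2s.
\end{equation}

\paragraph{Choosing a frame.}
Replace $\delta$ by $\delta^{1/10}$, so that scale parameters range over $[0,10]$. Let $\ell'$ be a copy of $\ell$ over $(t,x_{10})$, and put $z=(a'-a)_1$. Since $H(a_u\mid t,x_{10})=Au>0$ for $u>0$, we have $|z|=\delta^{o(1)}$. Let $m=z/|z|$, and let $n$ be a unit vector orthogonal to $m$. We have
\[
H(z\mid\ell,t)=H(a'_1\mid t,x_{10})=A,\qquad H(z\mid \ell_1,t_1)\le H(a'_1\mid t_1,x_1)=A.
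\]
Thus $z$ is independent of $(\ell,t)$ given $(\ell_1,t_1)$. Together with (A), this gives
\begin{equation}\label{indep}
I(\ell;t,z\mid\ell_1)=0,\qquad I(t;\ell,z\mid t_1)=0,
\end{equation}
and the same holds for $\ell'$. For parameters in $[1,10]$, define
\[
Q(\beta,\beta')=H\big((n\cdot a)_{\beta'}\mid a_\beta,x_{10},t,z\big),\qquad
P(\gamma,\gamma')=H\big((n\cdot x)_{\gamma'}\mid a_1,x_\gamma,t,z\big).
\]
By the chain rule, both satisfy the hypotheses of Lemma \ref{density}. By (B) and \eqref{indep}, $a_\gamma$ and $x_{10}$ are independent given $(a_\beta,x_\gamma,t,z)$ whenever $1\le\beta\le\gamma$. Hence, for $1\le\beta\le\beta'\le\gamma\le\gamma'$,
\begin{equation}\label{split}
H\big((n\cdot a)_{\beta'},(n\cdot x)_{\gamma'}\mid a_\beta,x_\gamma,t,z\big)=Q(\beta,\beta')+P(\gamma,\gamma').
\end{equation}

\paragraph{Finding the time set inside a slice.}
We claim that
\begin{equation}\label{fibre}
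P(j,j+1)\le B-s\qquad(j=3,5).
\end{equation}
Put $y'=\ell'(t_j)$. Given $z$, the variables $a_1$ and $a'_1$ are equivalent. Given $(a'_1,t)$, the vector $y'$ is a known translate of $x$ up to $O(\delta^{j+1})$. Therefore
\[
B-P(j,j+1)=H\big(y'_{j+1}\mid (n\cdot y')_{j+1},\,y'_j,\,a'_1,\,t,\,z\big).
\]
By \eqref{indep} for $\ell'$, we may replace $t$ by $t_j$ on the right. On the other hand,
\[
y'=\ell(t_j)-(t-t_j)z+O(\delta^{j+1}).
\]
Thus $(\ell,t_j,z)$ determines all of the conditioning variables, and together with $y'_{j+1}$ it determines $t_{j+1}$. The right side is therefore at least $H(t_{j+1}\mid\ell,t_j,z)$, which is at least $s$ by \eqref{indep} and \eqref{time}.

\paragraph{Planes and grains.}
Let $\beta>1$ be typical for $Q$, let $\gamma\ge\beta+1$ be typical for $P$, and suppose that $P'(\gamma)\le B-s$. We claim that
\begin{equation}\label{plany}
Q'(\beta)=0\quad\text{and}\quad P'(\gamma)\le B-1.
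\end{equation}
Put $(A_2,B_2)=(Q'(\beta),P'(\gamma))$ and $(A_1,B_1)=(A-A_2,B-B_2)$. These four numbers are nonnegative. Let $w=\gamma-\beta$ and $y=\ell(t_w)$, and condition on $(a_\beta,y_\gamma,t_w,z)$. Define
\[
\tau=\delta^{-w}(t-t_w),\qquad \lambda(\tau)=\delta^{-\beta}(a-a_\beta)\tau+\delta^{-\gamma}(y-y_\gamma).
\]
By \eqref{indep}, the bounded line $\lambda$ is independent of $t$, and $H(\tau_u\mid\lambda)\ge su$ for $u\le1$. Given $t$, its slope and its value at $\tau$ are rescaled versions of $a$ and $x$. Hence (B) and \eqref{split} give, for $0\le u\le h$ and small $h$,
\[
H(\lambda_u)=(A+B)u,\qquad H\big((n\cdot\lambda)_u\big)=(A_2+B_2)u+o(h),
\]
\[
H\big((n\cdot\lambda)_h\mid\lambda_u\big)=(A_2+B_2)(h-u)+o(h).
\]
By the chain rule, $H((m\cdot\lambda)_u\mid(n\cdot\lambda)_h)=(A_1+B_1)u+o(h)$.

At resolution $\delta^h$, the mutual information between the planar line $n\cdot\lambda$ and its point at time $\tau$ is $P(\gamma,\gamma+h)=B_2h+o(h)$. The corresponding quantity for $m\cdot\lambda$, given $(n\cdot\lambda)_h$, is at most $Bh-P(\gamma,\gamma+h)=B_1h+o(h)$. Apply Lemma \ref{planar} to each and let $h\to0$. We obtain $B_i\ge\psi_s(A_i+B_i)$, that is,
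\[
A_i=0\quad\text{or}\quad B_i\ge\min\{A_i+s,1\}\qquad(i=1,2).
\]
Since $B_1\ge s$, the second alternative always holds for $i=1$. Also $B_2\le B-s<1$. If $A_2>0$, it follows that $B_2\ge A_2+s$, and so $B\ge\min\{A+2s,1+s\}$. This contradicts \eqref{AB}. Thus $A_2=0$ and $B_1\ge\min\{A+s,1\}=1$, which proves \eqref{plany}.

By \eqref{fibre}, each of the intervals $(3,4)$ and $(5,6)$ contains a point that is typical for both $P$ and $Q$ and at which $P'\le B-s$. Let $\gamma$ be such a point in $(3,4)$. Apply \eqref{plany} twice, pairing $\gamma$ with a typical point of $(1,2)$ and with the chosen point of $(5,6)$. This gives $r:=P'(\gamma)\le B-1<s$ and $Q'(\gamma)=0$.

After refining and possibly exchanging the two coordinates, we can rescale $n$ to have the form $n=(-\vartheta,1)$ with $|\vartheta|\le1$. Take a limit of the windows $[\gamma,\gamma+h]$ as $h\to0$, carrying along $\vartheta$, rounded to the resolution of the window. By \eqref{indep} and \eqref{split}, we obtain a self-similar arrangement and a variable $\omega=(t,\vartheta)$ such that
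\begin{equation}\label{struct}
I(\ell;\omega)=0,\qquad H\big((n\cdot a)_u\mid x_u,\omega\big)=0,\qquad H\big((n\cdot x)_u\mid\omega\big)=ru\qquad(0\le u\le1).
\end{equation}
We work with this arrangement for the rest of the proof.

\paragraph{The frame cannot be constant.}
Suppose that $H(\vartheta_{1/2})=0$. After passing to the window $[0,1/2]$ and refining, $n$ is constant. By \eqref{struct}, $p$ determines $K=(n\cdot\ell)_1$. Let $\lambda$ be the planar line given by the first coordinate of $\ell(\cdot)$. Then $(K,\lambda_u)$ is a random plank of shape $(u,1)$, so by (C),
\[
H(\lambda_u\mid K)\ge(2-s)u-\eta,\qquad \eta=H(K)-s-\min\{0,c\}.
\]
The case $u=0$ shows that $\eta\ge0$. Since $\psi_s(2-s)=1$, Lemma \ref{planar} gives
\[
B=I(\ell;p)=H(K)+I(\ell;p\mid K)\ge1+s+\min\{0,c\},
\]
contrary to assumption. Hence $H(\vartheta_{1/2})>0$.

\paragraph{Comparing two frames.}
Fix $0<w<\min\{1/4,H(\vartheta_{1/2})\}$, and let $e$ be the largest number with $H(\vartheta_e\mid t_w)=0$. Since $H(t_w)\le w$, we have $e<1/2$. Refine so that $\vartheta_e$ is a function of $t_w$ and $(n\cdot a)_1$ is a function of $(x_1,\omega)$.

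Let $\omega^*=(t^*,\vartheta^*)$ be a copy of $\omega$ over $(\ell,t_w)$. By \eqref{struct}, $\ell$ is independent of the pair $(\omega,\omega^*)$, and $\omega$ is independent of $\omega^*$ given $t_w$. Moreover $|t-t^*|=\delta^{w+o(1)}$ and $|\vartheta-\vartheta^*|=\delta^{e+o(1)}$. Put
\[
D=\delta^{-w-e}(t-t^*)(\vartheta-\vartheta^*).
\]
We claim that
\begin{equation}\label{Dbound}
H(D_{u'}\mid D_u,\omega^*)\le r(u'-u)\qquad(0\le u\le u'\le w).
\end{equation}
Let $\ell'$ now be a copy of $\ell$ over $(x_1,\omega,\omega^*)$. Then $a'-a=\alpha(1,\vartheta)+O(\delta)$, where $\alpha$ is the first coordinate of $a'-a$. Since $A>0$, we have $|\alpha|=\delta^{o(1)}$. The variable $y=n^*\cdot\ell'(t^*)$ satisfies $H(y_u\mid\omega^*)=ru$ by \eqref{struct}, and
\[
y=n^*\cdot\ell(t^*)-\delta^{w+e}\alpha D+O(\delta).
\]
Thus $D_u$ and $y_{w+e+u}$ are equivalent given $(\ell,a'_w,\omega^*)$, for each $u\le w$. Next, $(\ell,\omega^*)$ determines $(t_w,x_w)$, so
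\[
H(a'_w\mid\ell,\omega^*)\le H(a'_w\mid t_w,x_w)=Aw=H(a'_w\mid\ell,\omega,\omega^*).
\]
It follows that $(\ell,a'_w)$ is independent of $\omega$ given $\omega^*$. We may therefore add $(\ell,a'_w)$ to the conditioning in \eqref{Dbound} without changing the left side. That side is then at most $H(y_{w+e+u'}\mid y_{w+e+u},\omega^*)=r(u'-u)$, as claimed. The same argument proves \eqref{Dbound} with $\omega$ in place of $\omega^*$.

\paragraph{Bootstrapping the slopes.}
Condition on $t_w$. Put $\zeta=(\delta^{-w}(t-t_w),\delta^{-e}(\vartheta-\vartheta_e))$, and define $\zeta^*$ in the same way. These are independent bounded variables, and
\[
f(u):=H(\zeta_u)=H(\zeta^*_u)\ge su\qquad(0\le u\le w).
\]
Both coordinates of $\zeta-\zeta^*$ have size $\delta^{o(1)}$, and their product is $D$. Let $k$ be the slope of $\zeta-\zeta^*$. Let $\sigma$ be the largest number in $[0,s]$ such that
\[
H(k_u\mid\zeta^*)\ge\sigma u\quad\text{and}\quad H(k_u\mid\zeta)\ge\sigma u\qquad(0\le u\le w).
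\]
The triple $(D_u,k_u,\zeta^*)$ determines $\zeta_u$, and similarly with the roles exchanged. Hence $\sigma\ge s-r>0$ by \eqref{Dbound}.

Let $u\in(0,w)$ be a point where $f$ is differentiable, and let $h<\min\{u,w-u\}$. Write $\zeta=\zeta_u+\delta^u(\xi,\chi)$. The pair $(\zeta_u,\zeta^*)$ determines $D_u$ and $k_u$. Given this pair, Taylor's theorem shows that $D_{u+h}$ is equivalent to $(\chi+k\xi)_h$, and that $k_{u+h}$ is equivalent to $(\chi-k\xi)_h$. Conditionally on $\zeta_u$, apply Lemma \ref{planar} to the line $\tau\mapsto\chi+\tau\xi$ at the time $\tau=\pm k$, with $d=f'(u)$ and $\eta=o(h)$. Since $\zeta$ and $\zeta^*$ are independent, the mutual information in that lemma is at most $H((\chi\pm k\xi)_h\mid\zeta_u,\zeta^*)$. Therefore
\[
\min\big\{H(D_{u+h}\mid D_u,\zeta^*),\ H(k_{u+h}\mid k_u,\zeta^*)\big\}\ge h\,\psi_\sigma(f'(u))-o(h).
\]
By \eqref{Dbound}, $\psi_\sigma(f')\le r<s=\psi_\sigma(2s-\sigma)$ almost everywhere, so $f'<2s-\sigma$ almost everywhere. Since $f(u)\ge su$, this forces $\sigma<s$. Concavity of $\psi_\sigma$ now gives
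\[
H(k_u\mid\zeta^*)\ge\int_0^u\psi_\sigma(f')\ge\frac{s}{2s-\sigma}f(u)\ge\frac{s^2}{2s-\sigma}\,u,
\]
and the same holds for $H(k_u\mid\zeta)$. But $\sigma<s^2/(2s-\sigma)\le s$, which contradicts the choice of $\sigma$.
\end{proof}

\section{From Proposition \ref{selfProp} to general arrangements}\label{redSec}
We now remove the assumption of self-similarity.

\begin{proposition}\label{entProp}
Every arrangement satisfies $I(\ell;p)\ge\Phi[0,1]+1+s$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{disc}, assuming Proposition \ref{entProp}]
If Proposition \ref{disc} fails for some $\eps$, take a sequence of counterexamples with $\eta,\delta\to0$. Necessarily $\Delta\le\delta^{-3}$, so we may assume that $\Delta=\delta^{-\kappa+o(1)}$. Choose $\ell\in L$ and then $t\in T_\ell$ uniformly, and round both. Regularity gives $H(t_w\mid\ell)=sw$, so this is an arrangement. By \eqref{plankCond}, $\Phi[0,1]\ge-\kappa$. Hence $H(p)=I(\ell;p)+s\ge1+2s-\kappa$, which is a contradiction.
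\end{proof}

Let $\theta\ge-1$ be the infimum of $I(\ell;p)-\Phi[0,1]-1$ over all arrangements. For the rest of the section we suppose that $\theta<s$, and we derive a contradiction.

If $K$ is a random plank, let $\ell^K$ be the bounded line obtained from $\ell$ by subtracting the center of $K$ and applying the linear map that takes the rectangle of $K$ to the unit square. Put
\[
W(K,d)=\big(K,\ t_d,\ \ell^K(t_d)_d\big).
\]

\begin{lemma}\label{rescale}
If $K$ is a random plank of shape $(u,v)$ and $0\le d\le1-v$, then
\[
I\big(K,(\ell^K)_d\,;\,W(K,d)\big)\ge\Phi[u,v+d]+(2-s)u+sv+(1+\theta)d.
\]
\end{lemma}
\begin{proof}
Condition on $K$. A plank of shape $(u',v')$ for $\ell^K$, with $v'\le d$, pulls back into a plank of some shape $(u'',v'')$ for $\ell$. Comparing norms and determinants gives $u''\ge u+u'$ and $u''+v''=u+u'+v+v'$. Since $2-s\ge s$, the conditional probability of this plank has exponent at least
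\[
\Phi[u,v+d]+(2-s)(u+u')+s(v+v')-H(K).
\]
Apply the definition of $\theta$ to $(\ell^K,t)$ at resolution $\delta^d$, and add $H(K)$ to both sides. If $d=0$, use $H(K)\ge\Lambda(u,v)$ instead.
\end{proof}

We call an arrangement \emph{broad} if $H(a_u\mid p)>0$ for all $u>0$.

\begin{lemma}\label{plankLem}
In a broad factored arrangement, for all $0\le u\le v\le1$,
\[
I(\ell;p)\ge\Phi[0,v]+\Phi[u,1]-G(u,v)+1+\theta+(s-\theta)(v-u).
\]
\end{lemma}
\begin{proof}
Let $e=v-u$, and let $K$ be a random plank of shape $(u,v)$ with $H(K)=\Lambda(u,v)$. Let $m$ and $n$ be unit vectors along the long and short sides of its rectangle. Since $I(\ell;p)=I(\ell;K,p)+I(K;p)-H(K)$, it suffices to show that
\begin{align}
I(\ell;K,p)&\ge\Phi[u,1]+(2-s)u+sv+(1+\theta)(1-v)+e,\label{inner}\\
I(K;p)&\ge\Phi[0,v]+(1+\theta)u+se.\label{outer}
\end{align}

\paragraph{Inside a plank.}
Put $d=1-v$, and write the right side of \eqref{inner} as $M+e$. For $0\le\nu\le e$, the pair $K_\nu=(K,(m\cdot\ell)_{u+\nu})$ is a random plank of shape $(u+\nu,v)$. The variable $W_\nu=W(K_\nu,d)$ is equivalent to
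\[
\big(K,\ t_d,\ (m\cdot a)_{u+\nu},\ (m\cdot\ell(t_d))_{u+d+\nu},\ (n\cdot\ell(t_d))_1\big),
\]
and Lemma \ref{rescale} gives $I(\ell;W_\nu)\ge M+(2-s)\nu$.

Condition on $W_0$. After subtracting a known affine function, the map $\tau\mapsto\delta^{-u-d}\,m\cdot\ell(t_d+\delta^d\tau)$ becomes a bounded planar line $\lambda$, and $\lambda_\nu$ is equivalent to $W_\nu$. Therefore
\[
H(\lambda_\nu\mid W_0)=I(\ell;W_\nu)-I(\ell;W_0)\ge(2-s)\nu-\eta,\qquad\eta:=I(\ell;W_0)-M\ge0.
\]
By \eqref{time}, Lemma \ref{planar} applies with $\tau=\delta^{-d}(t-t_d)$, $h=e$, and $\sigma=s$. Since $u+d+e=1$, the pair $(K,p)$ determines both $W_0$ and $(\tau,\lambda(\tau))_e$. Hence $I(\ell;K,p)\ge I(\ell;W_0)+e-\eta=M+e$.

\paragraph{Between planks.}
Let $(\ell',K')$ be a copy of $(\ell,K)$ over $p$, and put $z=a'-a$. By broadness, $|z|=\delta^{o(1)}$. After refining and possibly exchanging the two copies, we may assume that $|n\cdot z|\le|n'\cdot z|$ and that
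\[
\max\{|n'\cdot z|,\delta^e\}=\delta^{\nu+o(1)}
\]
for some $\nu\in[0,e]$. Then $n'=\pm n+O(\delta^\nu)$. Since $\ell'(t)-\ell(t)=O(\delta)$, we also have $n'\cdot(\ell'-\ell)=O(\delta^\nu)$.

Round $n$ to a point $\tilde n$ of a fixed $\delta^\nu$-net of the circle. Then $Y=(\tilde n,(\tilde n\cdot\ell)_\nu)$ is a random plank of shape $(0,\nu)$. Since $u+\nu\le v$, the plank $K$ determines $(Y,(\ell^Y)_u)$. Let $Y'$ be the corresponding plank for $\ell'$. By the previous paragraph, $\ell$ determines $Y'$. Moreover, both $\ell$ and $\ell'$ are bounded after rescaling by $Y'$, and their rescaled values at time $t$ differ by $O(\delta^{1-\nu})=O(\delta^u)$. Thus $(\ell,t_u)$ determines the variable $W(Y',u)$ associated to $\ell'$. By Lemma \ref{rescale},
\[
I(K';\ell,t_u)\ge\Phi[0,v]+s\nu+(1+\theta)u.
\]
Suppose that $\nu<e$, and let $\ell^c$ be the center of $K'$. The affine function $n'\cdot(\ell-\ell^c)$ has slope of size $\delta^{\nu+o(1)}$, and it is $O(\delta^v)$ at time $t$. Hence $(\ell,K')$ determines $t_{v-\nu}$, and \eqref{time} gives
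\[
I(K';t\mid\ell,t_u)\ge s(e-\nu).
\]
This is trivially true if $\nu=e$. Adding the last two displays and using $I(K';\ell,t)=I(K';p)=I(K;p)$, we obtain \eqref{outer}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{entProp}]
Call a factored arrangement \emph{extremal} if $I(\ell;p)=\Phi[0,1]+1+\theta$. One exists: take a limit of a minimizing sequence and apply Lemma \ref{factor}, which preserves $I(\ell;p)$ and cannot decrease $\Phi$.

For any arrangement, put $F(\beta,\gamma)=I(\ell_\gamma;\ell_\beta,t,x_\gamma)$. Lemma \ref{rescale} with $K=\ell_\beta$ gives
\begin{equation}\label{window}
F(\beta,\gamma)\ge\Phi[\beta,\gamma]+2\beta+(1+\theta)(\gamma-\beta).
\end{equation}
We call $[\beta,\gamma]$ \emph{tight} if equality holds. A tight window of a factored arrangement is extremal. Extremal arrangements are broad: if $p$ determined $a_\beta$ for some $\beta>0$, then \eqref{window} would give
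\[
I(\ell;p)=F(\beta,1)\ge\Phi[0,1]+1+\theta+(1-\theta)\beta.
\]

\paragraph{Splitting a tight window.}
Work in a factored arrangement. Suppose that $[\beta,\gamma]$ is tight, that $\beta\le u\le v\le\gamma$, and that $G(u,v)$ equals either $\Phi[u,\gamma]$ or $\Phi[\beta,v]$. We claim that $u=v$, and that $[\beta,u]$ and $[u,\gamma]$ are tight.

Indeed, $\Phi[\beta,v]+\Phi[u,\gamma]-G(u,v)\ge\Phi[\beta,\gamma]$. Since $\theta<s$, Lemma \ref{plankLem}, applied to the window, forces $u=v$. Next, the chain rule gives
\[
H(\ell_\gamma\mid\ell_\beta,t,x_\gamma)\le H(\ell_u\mid\ell_\beta,t,x_u)+H(\ell_\gamma\mid\ell_u,t,x_\gamma),
\]
that is, $F(\beta,\gamma)\ge F(\beta,u)+F(u,\gamma)-g(u)-2u$. Strict inequality in \eqref{window} for either part would therefore give strict inequality for $[\beta,\gamma]$.

\paragraph{There are few splitting scales.}
In an extremal arrangement, consider the closed sets
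\[
Z^+=\{u:g(u)=\Phi[u,1]\},\qquad Z^-=\{u:g(u)=\Phi[0,u]\}.
\]
We claim that both are null. Let $Z$ be either one. If $\beta<\gamma$ lie in $Z$, then $\Phi[\beta,\gamma]=\min\{g(\beta),g(\gamma)\}$, and splitting twice shows that $[\beta,\gamma]$ is tight.

Suppose that $Z$ has positive measure. Choose a density point $u_0\in Z$ at which $c=g'(u_0)$ exists, and take a limit of the windows $[u_0,u_0+h]$ as $h\to0$. Since $F$ and $\Phi$ are Lipschitz, the limit satisfies $g(u)=cu$, Property (C), and
\begin{equation}\label{linear}
F(\beta,\gamma)=\min\{c\beta,c\gamma\}+2\beta+(1+\theta)(\gamma-\beta).
\end{equation}
Here the upper bound holds because rounding the time in a window can only decrease $F$, and the lower bound is \eqref{window}. For the same reason, these three properties pass to every window of the limit.

For $h=1/N$, the chain rule gives $\sum_{j<N}I(t_h;\ell_{(j+1)h}\mid\ell_{jh})\le h$. So some window of length $h$ satisfies $I(\ell;t)\le h$ in its own normalization. Taking a second limit gives Property (A). Then $F(\beta,\gamma)=H(a_\beta,x_\gamma\mid t)$, and \eqref{linear} is Property (B) with $A+B=2+c$ and $B=1+\theta+\min\{0,c\}$. This contradicts Proposition \ref{selfProp}, and proves the claim.

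By the splitting step, every value of the continuous function $u\mapsto\Phi[u,1]$ belongs to $g(Z^+)$. This set is null because $g$ is Lipschitz. The function is therefore constant, and the same holds for $u\mapsto\Phi[0,u]$. Thus
\begin{equation}\label{balanced}
g(0)=g(1)=\Phi[0,1]=0\quad\text{in every extremal arrangement.}
\end{equation}
In particular, $Z^+$ is the zero set of $g$, and by the splitting step $G$ has no zeros off the diagonal. Pass to the window given by a component of $[0,1]\setminus Z^+$. We obtain an extremal arrangement with $I(\ell;p)=1+\theta$ and
\begin{equation}\label{strict}
G(u,v)>0\quad\text{unless }(u,v)=(0,0)\text{ or }(1,1).
\end{equation}

\paragraph{Restricting to a ball.}
Fix $0<w<1$ and condition on $p_w$. The line $\tau\mapsto\delta^{-w}(\ell(t_w+\delta^w\tau)-x_w)$ and the time $\delta^{-w}(t-t_w)$ form an arrangement at resolution $\delta^{1-w}$, by \eqref{time}. Its slope is $a$ and its point is equivalent to $p$, so it is broad. Factor these arrangements simultaneously using Lemma \ref{factor}, and apply Lemma \ref{plankLem} at a shape that minimizes their common function $G$.

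In the original normalization, we obtain $0\le u\le v\le1-w$ and a function $K$ of $(\ell,p_w)$ with two properties. First, $(K,p_w)$ confines $a$ to a $\delta^u\times\delta^v$ rectangle and $\ell(t_w)$ to a parallel $\delta^{u+w}\times\delta^{v+w}$ rectangle. Second, with $e=v-u$,
\[
I(\ell;p\mid p_w)\ge H(K\mid p_w)-(2-s)u-sv+(1+\theta)(1-w)+(s-\theta)e.
\]
Add $I(\ell;p_w)$ to both sides and use $I(\ell;p)=1+\theta$. This gives
\begin{equation}\label{cheap}
I(\ell;K,p_w)\le2u+(1+\theta)w+\theta e.
\end{equation}

\paragraph{Changing the shading.}
Choose a new time $\tilde t$ uniformly among the grid points of the dyadic interval represented by $t_w$, with no further dependence on the other variables. Then $(\ell,\tilde t)$ is a factored arrangement with the same function $G$. Write $\tilde F$ for its function $F$, and put $\gamma=v+w$.

The triple $(K,p_w,\tilde t)$ determines $\ell_u$. It also confines $\ell(\tilde t)$ to a $\delta^{\gamma-e}\times\delta^\gamma$ rectangle, so it leaves entropy at most $e$ in $\ell(\tilde t)_\gamma$. By \eqref{cheap},
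\[
\tilde F(u,\gamma)\le I(\ell;K,p_w)+e\le2u+(1+\theta)(\gamma-u).
\]
Since $\Phi[u,\gamma]\ge0$, comparison with \eqref{window} shows that $\Phi[u,\gamma]=0$ and that $[u,\gamma]$ is tight for $(\ell,\tilde t)$. Applying \eqref{balanced} to this window gives $g(u)=g(\gamma)=0$. As $u<\gamma$, \eqref{strict} forces $u=0$ and $v=1-w$.

Thus $(K,p_w)$ confines $\ell$ to a plank of shape $(0,1-w)$, and \eqref{cheap} gives
\[
\Lambda(0,1-w)\le I(\ell;K,p_w)\le\theta+w.
\]
Letting $w\to0$, we find $G(0,1)\le\theta-s<0$. This contradicts \eqref{strict}, so $\theta\ge s$.
\end{proof}

\begin{remark}
For arbitrary fibres of Hausdorff dimension $s$, one knows \eqref{time} only for $w=0$. That weaker condition is not preserved by restriction to a ball, and it does not control the ranges of time scales used in Lemma \ref{plankLem}. These are the main obstacles to proving all of Conjecture \ref{conj} by this method.
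\end{remark}

\appendix
\section{Sharpness of Proposition \ref{disc}}\label{sharp}
We iterate Wolff's lattice example \cite{w99} and take a product. Given $\eta>0$, fix an integer $J>2/\eta$. Let $N$ be large, and put $\delta=N^{-J}$, $k=\lfloor N^s\rfloor$, and $r=\lfloor N^{(1-s)/2}\rfloor$. For $M\le N$ define
\[
S(M)=\Big\{\sum_{j=0}^{J-1}\frac{i_j}{2M}N^{-j}:\ i_j\in\{0,\dots,M-1\}\Big\}.
\]
Implicit constants may depend on $J$, and we ignore constant factors in separation. The set $T=S(k)$ is $(\delta,s,O(N))$-regular, and hence $(\delta,s,\delta^{-\eta})$-regular.

Let $L_0$ consist of the planar lines with slope in $S(r)$ and intercept in $S(rk)$. A ball of radius $\rho=N^{-j}/M$, where $0\le j<J$ and $1\le M\le N$, contains a proportion
\[
\lesssim\big((r^2k)^j\min\{r,M\}\min\{rk,M\}\big)^{-1}\lesssim\rho
\]
of $L_0$. Let $L=L_0\times L_0$. A $\rho_1\times\rho_2$ plank confines one of the two planar components to a ball of radius $O(\rho_1)$. Once that component is fixed, it confines the other to a ball of radius $O(\rho_2)$. Hence \eqref{plankCond} holds with $\Delta\lesssim1$.

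For $\lambda\in L_0$ and $t\in T$, we have $\lambda(t)=\sum_{j<J}n_jN^{-j}/(4rk)+O(\delta)$ with integers $n_j=O(rk)$. With $T_\ell=T$ for all $\ell$, the covering number in \eqref{discBound} is therefore
\[
\lesssim k^J(rk)^{2J}\le\delta^{-1-2s}.
\]

\end{document}
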